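# Kinetic limit of a weakly interacting Fermi gas at positive temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study time correlations in the Gibbs state of a three-dimensional gas of fermions with two spin states, when the mean number of particles $N$ tends to infinity. The pair interaction is scaled so that the mean free path is comparable to the size of the system. We prove that the fluctuations of the phase-space density evolve according to the linearized Uehling–Uhlenbeck (quantum Boltzmann) equation. This holds at every positive temperature, for every chemical potential and on every bounded interval of kinetic times, with no assumption on the dynamics. The proof has two parts. First, a unitary transformation turns the interacting Gibbs state into a Fock vacuum. Then, we construct an approximate solution in which excitations split but do not recombine, and we control it by dispersive estimates.

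**Contents.** 1. Introduction. 2. Preliminaries. 3. Reduction to a Hamiltonian with a vacuum. 4. Evolution on the kinetic time scale.

## 1 Introduction

### 1.1 Motivation and context

The energy of a dilute Fermi gas is now well understood. Its first correction in the scattering length $a$ was derived in [17], and the Huang–Yang correction in [14]. Gamet [13] considers $N$ trapped particles with Hamiltonian
$$\sum_j\big(-\hbar^2\Delta_j+V_{\rm ext}(x_j)\big)+\sum_{j<l}w_N(x_j-x_l),\qquad \hbar=N^{-1/3}.$$
For $a\sim N^{-\alpha}$ and $1/3<\alpha<34/81$, he shows that the interaction adds a term proportional to $a\int\rho_\uparrow\rho_\downarrow$ to the Thomas–Fermi energy.

These results describe how scattering shifts energies. Scattering also changes momenta, which drives the gas to equilibrium. The mean free path $(Na^2)^{-1}$ is of order one when $a\sim N^{-1/2}$. For a weak potential $w$, the phase-space density $m(\tau,x,k_1)$ is then expected to solve the Uehling–Uhlenbeck equation [21]
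$$\partial_\tau m+2k_1\cdot\nabla_xm=\frac1{(2\pi)^5}\int\delta(\Theta)\,\mathcal W\,\big[m_3m_4(1-m_1)(1-m_2)-m_1m_2(1-m_3)(1-m_4)\big]dk_2dk_3.\tag{1.1}$$
Here $m_j=m(\tau,x,k_j)$, $k_4=k_1+k_2-k_3$, and
$$\Theta=|k_1|^2+|k_2|^2-|k_3|^2-|k_4|^2,\qquad \mathcal W=\hat w(k_1-k_3)^2+\hat w(k_1-k_4)^2-\hat w(k_1-k_3)\hat w(k_1-k_4).$$

Deriving (1.1), or its linearization, from the Schrödinger equation is a long-standing problem. Perturbation series were analyzed in [15, 3]. The derivations in [11, 7] assume properties of the evolved state. In [6], collision terms are obtained as a small correction to the initial data. Lukkarinen and Spohn [18] formulated the kinetic conjecture for equilibrium time correlations of quantum fluids. They proved exponential decay of the field correlation for a classical lattice Schrödinger field at short kinetic times [19].

Much more is known for classical systems. The linearized Boltzmann equation was derived for hard spheres in [2] for short times and in [4] for all times. Nonlinear kinetic equations were derived for waves in [8], and for hard spheres over long times in [9]. We know of no unconditional derivation, on the kinetic time scale, for a gas of mutually interacting quantum particles. We give one for the linearization of (1.1).

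### 1.2 Main result

On the fermionic Fock space over $L^2(\mathbb R^3/\mathbb Z^3;\mathbb C^2)$, let
$$H=\sum_j(-\hbar^2\Delta_j-\mu)+\hbar^{1/2}\sum_{j<l}w_\hbar(x_j-x_l),\qquad \rho=\frac{e^{-\beta H}}{\operatorname{Tr}e^{-\beta H}},\tag{1.2}$$
where $w_\hbar$ is the periodization of $w(\cdot/\hbar)$. The mean particle number is $N\sim\hbar^{-3}$, and the scattering length is of order $\hbar^{3/2}\sim N^{-1/2}$. We assume that
$$\hat w(k)=\int w(x)e^{-ik\cdot x}dx\quad\text{is radial, nonnegative and belongs to }C_c^\infty(\mathbb R^3).\tag{H}$$

For $k\in2\pi\hbar\mathbb Z^3$, let $a_{k\sigma}$ annihilate the plane wave $e^{ik\cdot x/\hbar}$ with spin $\sigma$. For $\xi\in2\pi\mathbb Z^3$, the fluctuation of the phase-space density, tested against $e^{i\xi\cdot x}f(k)$, is
$$F_f=\hbar^{3/2}\sum_{k,\sigma}f(k)\Big(a^*_{k+\hbar\xi,\sigma}a_{k\sigma}-\operatorname{Tr}\big(\rho\,a^*_{k+\hbar\xi,\sigma}a_{k\sigma}\big)\Big).$$

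Set $\varepsilon(k)=|k|^2-\mu$ and $\nu=(1+e^{\beta\varepsilon})^{-1}$. Let $\mathcal H$ be the Hilbert space with scalar product
$$\langle g,f\rangle_\nu=\frac2{(2\pi)^{3}}\int\nu(1-\nu)\,\bar gf\,dk.$$
With $\Delta f=f_1+f_2-f_3-f_4$, the linearized collision operator is defined by
$$\langle g,\mathcal Lf\rangle_\nu=\frac{\pi}{(2\pi)^9}\int\delta(\Theta)\,\mathcal W\,\nu_1\nu_2(1-\nu_3)(1-\nu_4)\,\overline{\Delta g}\,\Delta f\,dk_1dk_2dk_3.\tag{1.3}$$
Inserting $m=\nu+\nu(1-\nu)h$ in (1.1) gives, to first order, $\partial_\tau h+2k\cdot\nabla_xh=-\mathcal Lh$.

**Theorem 1.1 (Main result: linearized quantum Boltzmann equation).** *Assume* (H). *Let $\beta>0$, $\mu\in\mathbb R$, $\xi\in2\pi\mathbb Z^3$ and $f,g\in C_c^\infty(\m\mathbb R^3)$. For every $\tau_0>0$,*
$$\lim_{\hbar\to0}\ \sup_{0\le\tau\le\tau_0}\Big|\operatorname{Tr}\big(\rho\,F_g^*\,e^{i\tau H/\hbar}F_f\,e^{-i\tau H/\hbar}\big)-\big\langle g,e^{\tau(2i\xi\cdot k-\mathcal L)}f\big\rangle_\nu\Big|=0.$$

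**Remark 1.2 (Comments on Theorem 1.1).**

- The limit contains transport, the gain and loss terms, and Pauli blocking. The state $\rho$ is the exact interacting Gibbs state, and $H$ has no momentum cutoff.
- Neither $\tau_0$ nor $\beta$ has to be small. In particular, the theorem exhibits irreversibility. For $\xi=0$, letting $\hbar\to0$ and then $\tau\to\infty$ projects $f$ onto the collision invariants $\ker\mathcal L$.
- The setting differs from [13] in two ways. There is no trap. Also, $a$ is small because the potential is weak, while its range is $\hbar$, so the cross-section is given by the Born approximation.
- We do not derive the nonlinear equation (1.1). The proof relies on the invariance of $\rho$.

### 1.3 Plan of the paper

Let us first describe the mechanism. An observable applied to $\rho^{1/2}$ is a vector in a Hilbert space, and this vector evolves unitarily. The observable $F_f$ creates one particle–hole pair. Each excitation can split into three, and the fragments then disperse. If they recombine, they do so almost at once. These immediate recombinations produce $\mathcal L$ on the initial pair and a damping on all later excitations. We construct a vector that follows these rules and check that it nearly solves the exact equation. Unitarity then controls the error, so no perturbation series has to be summed.

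Section 2 introduces the notation. In Section 3 we remove high momenta and transform $\rho^{1/2}$ into a Fock vacuum. In Section 4 we construct the approximate solution. The main point there is to limit the number of excitations, which we do with an artificial damping that grows very quickly with that number.

Several ideas come from earlier work. The thermal Fock space is due to Araki and Wyss [1]. Purified Gibbs states are treated as gapped ground states in the literature on Gibbs sampling, for instance [20]. Our use of this idea combines a Schrieffer–Wolff transformation with a relative bound in the spirit of [10]. Lemma 4.3 is a Kato smoothing estimate, as in [16]. Stopping an expansion by unitarity or by invariance of the equilibrium is central in [12, 19, 4]. Approximate solutions graded by polynomial degree appear for stochastic equations in [5]. No theorem from these papers is needed below.

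## 2 Preliminaries

### 2.1 Some general notation

Set $\lambda=\hbar^{1/2}$ and dilate the torus to side $L=\lambda^{-2}$. Then $H=H_0+\lambda V$, where $H_0=d\Gamma(\varepsilon)$ and $V$ is the pair interaction $w$. The time is $t=\tau\lambda^{-2}\le t_0:=\tau_0\lambda^{-2}$, and $F_f$ transfers the momentum $q=\lambda^2\xi$. Note that $\|F_f\|\le CL^{3/2}$.

Let $\Lambda=|\log\lambda|^{2/3}$, and let $n_0$ be an even integer closest to $|\log\lambda|^{1/10}$. We write $X\lessapprox Y$ if $X\le C_\eta\lambda^{-\eta}Y$ for every $\eta>0$. Then
$$(\Lambda n_0)^{Cn_0}\le e^{C\Lambda n_0}\lessapprox1,\qquad e^{-\Lambda^2/C}=O(\lambda^\infty).\tag{2.1}$$
Constants $C$ may depend on the data of Theorem 1.1, but not on $\lambda$. We fix a smooth radial function $0\le\chi\le1$, equal to $1$ for $|k|\le1$ and to $0$ for $|k|\ge2$.

### 2.2 The collision operator

Let $\mathcal L_\Lambda$ be given by (1.3) with the additional factor $\prod_{j=1}^4\chi(k_j/\Lambda)^2$.

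**Lemma 2.1 (Properties of $\mathcal L$).** *The operator $\mathcal L$ is bounded, $0\le\mathcal L_\Lambda\le\mathcal L$, and $\mathcal L_\Lambda\to\mathcal L$ strongly.*

*Proof.* We have $|\Delta f|^2\le4\sum|f_j|^2$, and the measure in (1.3) is symmetric. It is therefore enough to bound $\int\delta(\Theta)\hat w(k_1-k_3)^2\nu_2\,dk_2dk_3$ uniformly in $k_1$. With $p=k_3-k_1$, we have $\Theta=2p\cdot(k_2-k_1-p)$. The integrals of $\nu$ over planes are uniformly bounded, so we obtain the bound $C\int\hat w(p)^2|p|^{-1}dp$. The quadratic forms converge by dominated convergence. Since $\mathcal L-\mathcal L_\Lambda$ is nonnegative and uniformly bounded, this implies strong convergence. ∎

### 2.3 Vertices

Consider fermionic modes $d_k$, $k\in\frac{2\pi}L\mathbb Z^3$, with finitely many internal indices that we leave implicit. Let $\mathcal N$ be the number operator. We call its eigenspace with eigenvalue $n$ *level $n$*.

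A *vertex of type $(p,p')$*, with $p+p'\ge2$ even, is an operator
$$T=L^{-3(p+p'-2)/2}\sum_{k_1+\dots+k_p=k_1'+\dots+k'_{p'}}\mathsf t(k,k')\,d^*_{k_1}\cdots d^*_{k_p}d_{k_1'}\cdots d_{k'_{p'}}.$$
The kernel $\mathsf t$ is a smooth function on the indicated hyperplane, supported where all momenta are at most $2\Lambda$. We denote by $|T|$ its $C^{3(p+p')}$ norm. A vertex is *regular* if each derivative of its kernel is $\lessapprox1$. It is *mixed* if $p,p'\ge1$. The degrees $p+p'$ will always be bounded independently of $\lambda$.

Let $D_y=L^{-3/2}\sum_k\chi(k/2\Lambda)e^{ik\cdot y}d_k$, and define
$$\pi(\psi)=\sup_x\Big(\int\|D_yD_{y+x}\psi\|^2dy\Big)^{1/2},$$
where the supremum also runs over the internal indices. This quantity measures the amplitude for finding two excitations at a prescribed relative position.

**Lemma 2.2 (Bounds on vertices).**

1. *The commutator of two regular vertices is a constant plus a finite sum of regular vertices. Moreover $\|T\|\lessapprox L^3|T|$.*
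2. *If $T$ is mixed, then $|\langle\psi,T\psi\rangle|\lessapprox|T|\langle\psi,\mathcal N\psi\rangle$.*
3. *If $T$ is mixed and $\psi$ has level at most $3n_0$, then $\|T\psi\|\lessapprox|T|\|\psi\|$. If in addition $p'\ge2$, then $\|T\psi\|\lessapprox|T|\pi(\psi)$.*

*Proof.* After normal ordering, each term of a commutator has at least one contraction. Its kernel is a normalized Riemann sum of products of the two kernels, over momenta bounded by $2\Lambda$. This proves the first claim.

By Fourier inversion, $T$ is a superposition, with total weight at most $C\Lambda^C|T|$, of elementary vertices
$$\int D^*_{y+x_1}\cdots D^*_{y+x_p}D_{y+x_1'}\cdots D_{y+x'_{p'}}\,dy.\tag{2.2}$$
The remaining claims follow from
$$\|D_y\|\le C\Lambda^{3/2},\qquad\int D_y^*D_y\,dy\le\mathcal N,\qquad\Big\|\int D_y^*\Phi(y)dy\Big\|^2\le(n+1)\int\|\Phi(y)\|^2dy.\tag{2.3}$$
In the last inequality $\Phi(y)$ has level $n$, and the inequality is dual to the second one. ∎

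The same argument applies to vertices that transfer the momentum $q$. Up to a constant, $F_f$ is $L^{-3/2}$ times such a vertex.

### 2.4 The thermal Fock space

In this subsection we keep only the modes $|k|\le4\Lambda$. Let $\mathfrak F$ be the space of operators on their Fock space, with the Hilbert–Schmidt scalar product. Let $\rho_0$ be the free Gibbs state and $\Omega=\rho_0^{1/2}$. For an odd operator $Y$, put
$$\ell(Y)X=YX,\qquad r(Y)X=(-1)^NX(-1)^NY,$$
where $N$ is the physical particle number. We also write $\ell(Y)$ for left multiplication by an even operator. With $u=\sqrt{1-\nu}$ and $v=\sqrt\nu=e^{-\beta\varepsilon/2}u$, the operators
$$b_{k\sigma}=u\,\ell(a_{k\sigma})-v\,r(a_{k\sigma}),\qquad c_{k\sigma}=v\,\ell(a^*_{k\sigma})-u\,r(a^*_{k\sigma})$$
satisfy the canonical anticommutation relations and annihilate $\Omega$. Thus $\mathfrak F$ is a Fock space with modes $d_{k,+}=b_k$ and $d_{k,-}=c_{-k}$. We have
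$$\ell(a_k)=ub_k+vc_k^*,\qquad r(a_k)=-vb_k+uc_k^*,\qquad [H_0,\cdot\,]=\sum\varepsilon(k)(b_k^*b_k-c_k^*c_k).$$

We use translation invariance, spin rotations, conservation of the charge $\sum(b^*b-c^*c)$, and one further symmetry. Let $\mathcal TX=X^{\mathsf T}$ be transposition in the occupation number basis, in which the $a_{k\sigma}$ are real matrices. It is a linear unitary involution that fixes $\Omega$, and $\mathcal Tb_k\mathcal T=-c_k(-1)^{\mathcal N}$. Hence conjugation by $\mathcal T$ preserves regular vertices and their types. Our Hamiltonians are real symmetric matrices in this basis. So $\mathcal T$ fixes their Gibbs states and anticommutes with $[H,\cdot\,]$.

## 3 Reduction to a Hamiltonian with a vacuum

Let $V_\Lambda$ be obtained from $V$ by replacing each $a_k$ with $\chi(k/\Lambda)a_k$, and let $H_\Lambda=H_0+\lambda V_\Lambda$. Let $A$ be the part of type $(3,1)$ of the operator $[V_\Lambda,\cdot\,]$ on $\mathfrak F$. It splits one excitation into three, and $|A|\le C$. Finally, set
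$$\psi_f=L^{-3/2}\sum_{k,\sigma}f(k)u(k+q)v(k)\,b^*_{k+q,\sigma}c^*_{k\sigma}\Omega.$$
This section is devoted to the following statement.

**Proposition 3.1 (Effective Hamiltonian).** *There is a self-adjoint operator*
$$K=K_0+\lambda(A+Z)+\lambda^2K_2+K_3,\qquad Z=A^*+Z_0,$$
*on $\mathfrak F$ such that, uniformly in $0\le t\le t_0$,*
$$\operatorname{Tr}\big(\rho F_g^*e^{itH}F_fe^{-itH}\big)=\langle\psi_g,e^{itK}\psi_f\rangle+o(1).\tag{3.1}$$
*Its terms have the following properties.*

1. *$K_0=d\Gamma(E)$, where $E_\pm(k)=\pm(\varepsilon+\lambda\varepsilon_1)(\pm k)$ and $\varepsilon_1$ is a real regular kernel.*
2. *$Z_0$ is a regular vertex of type $(2,2)$, and $K_2$ is a self-adjoint finite sum of regular mixed vertices.*
3. *$\|K_3\psi\|\lessapprox\lambda^3\|\psi\|$ for $\psi$ of level at most $3n_0$.*
4. *$K_0$, $A$, $Z_0$ and $K_2$ commute with spin rotations and with the charge, and anticommute with $\mathcal T$.*

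### 3.1 Imaginary time expansion

Let $N_>=d\Gamma\big(1-\chi(4k/\Lambda)\big)$. For $\theta\in[0,1]$, let $\rho'$ be the Gibbs state of $H'=H_\Lambda-\theta N_>$. Put $X(s)=e^{s\beta(H_0-\theta N_>)}Xe^{-s\beta(H_0-\theta N_>)}$ and
$$X^{(M)}=\sum_{m=0}^M(\beta\lambda)^m\int_{0<s_1<\dots<s_m<1/2}\big[V_\Lambda(s_1),\dots[V_\Lambda(s_m),X(1/2)]\dots\big]ds.$$

**Lemma 3.2 (Moving an operator through the Gibbs state).** *Let $M$ be fixed, and let $X=a_{k\sigma}$ with $|k|\le4\Lambda$, or $X=F_f$. Then $\|X^{(M)}\|\lessapprox L^{3/2}$ and*
$$\|X\rho'^{1/2}-\rho'^{1/2}X^{(M)}\|_2\lessapprox\lambda^{M+1}L^{3/2}.\tag{3.2}$$
*Moreover $\operatorname{Tr}\rho'N_>=O(\lambda^\infty)$, uniformly in $\theta$.*

*Proof.* By (H), momentum transfers are bounded. Hence $|\Theta|\le C\Lambda$ on the support of the kernel of $V_\Lambda$, and $V_\Lambda(s)$ is a regular vertex in the modes $a_k$ by (2.1). As in Lemma 2.2, each nested commutator is $L^{-3/2}$ times an integral over the torus of operators of norm $\lessapprox1$. So its norm is $\lessapprox L^{3/2}$.

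Let $X_s$ be the Dyson series of $e^{s\beta H'}Xe^{-s\beta H'}$ truncated at order $M$, so that $X_{1/2}=X^{(M)}$. Then $\|\partial_sX_s-\beta[H',X_s]\|\lessapprox\lambda^{M+1}L^{3/2}$. We differentiate $\rho'^sX_s\rho'^{1/2-s}$ and use Hölder's inequality $\|\rho'^sY\rho'^{1/2-s}\|_2\le\|Y\|$. This gives (3.2).

Every term of $a_k^{(M)}$ contains a factor bounded by $Ce^{-\beta\varepsilon(k)/2}$. Since $M$ is arbitrary, (3.2) and (2.1) give $\operatorname{Tr}\rho'a_k^*a_k=O(\lambda^\infty)$ for $\Lambda/4\le|k|\le2\Lambda$. The modes with $|k|>2\Lambda$ are free, and their total occupation is also $O(\lambda^\infty)$. ∎

### 3.2 Removal of high momenta

Let $\rho_\Lambda$ be the Gibbs state of $H_\Lambda$.

**Lemma 3.3 (Momentum cutoff).** *Replacing $(H,\rho)$ by $(H_\Lambda,\rho_\Lambda)$ changes the left side of* (3.1) *by $O(\lambda^\infty)$.*

*Proof.* Step 1. Let $Q\le N_>$ be the projection onto states having a particle with $|k|\ge\Lambda/2$. Since momentum transfers are bounded, $V-V_\Lambda=(V-V_\Lambda)Q$. Also $|V-V_\Lambda|\le CN^2$ on each particle sector. Under $\rho_\Lambda$, the event $N>\lambda^{-7}$ contributes $O(\lambda^\infty)$ to every moment of $N$, because there are only $O(\Lambda^3L^3)$ interacting modes. Thus Lemma 3.2 gives $\operatorname{Tr}\rho_\Lambda(V-V_\Lambda)=O(\lambda^\infty)$.

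Step 2. We claim that
$$V\ge V_\Lambda-C\Lambda^3N_>.\tag{3.3}$$
Write $\chi_\Lambda=\chi(-i\nabla/\Lambda)$ and $e^{ip\cdot x}=\chi_\Lambda e^{ip\cdot x}\chi_\Lambda+h_p$, and insert this in
$$V=\frac1{2L^3}\sum_p\hat w(p):\!d\Gamma(e^{ip\cdot x})\,d\Gamma(e^{-ip\cdot x})\!:.$$
For $p\in\operatorname{supp}\hat w$, the operator $h_p$ involves only momenta above $\Lambda/2$. The term quadratic in $h$ is at least $-CN_>$, because $\hat w\ge0$ and $:\!d\Gamma(h_p)d\Gamma(h_p^*)\!:\ \ge-d\Gamma(h_ph_p^*)$.

The cross term is $\sum_\sigma\int\tilde a^*_{y\sigma}\,d\Gamma(w_y-\chi_\Lambda w_y\chi_\Lambda)\,\tilde a_{y\sigma}\,dy$. Here $w_y$ is the periodization of $w(\cdot-y)$, and $\tilde a_{y\sigma}$ is the field with cutoff $\chi_\Lambda$. With $1_>$ the projection onto $|k|\ge\Lambda/2$, we have
$$\pm(w_y-\chi_\Lambda w_y\chi_\Lambda)\le1_>\big(|w_y|+\chi_\Lambda|w_y|\chi_\Lambda\big)1_>.$$
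The integral of the right side over $y$ is at most $C1_>$. For every one-body operator $h\ge0$, we have $\tilde a^*d\Gamma(h)\tilde a\le\|\tilde a\|^2d\Gamma(h)\le C\Lambda^3d\Gamma(h)$. This proves (3.3).

Step 3. Let $\mathcal E_{H}(\cdot)$ be the free energy functional of $H$, and $\mathcal E_H^{\min}$ its minimum. By Step 1, $\mathcal E_H^{\min}\le\mathcal E^{\min}_{H_\Lambda}+O(\lambda^\infty)$. Integrating the last claim of Lemma 3.2 over $\theta$ gives $\mathcal E^{\min}_{H_\Lambda-N_>}=\mathcal E^{\min}_{H_\Lambda}+O(\lambda^\infty)$. By (3.3), $H\ge H_\Lambda-N_>/2$, and so
$$\mathcal E_H^{\min}=\mathcal E_H(\rho)\ge\tfrac12\mathcal E_{H_\Lambda}(\rho)+\tfrac12\mathcal E^{\min}_{H_\Lambda-N_>}.$$
Therefore the relative entropy $\beta\big(\mathcal E_{H_\Lambda}(\rho)-\mathcal E^{\min}_{H_\Lambda}\big)$ is $O(\lambda^\infty)$. Pinsker's inequality gives $\|\rho-\rho_\Lambda\|_1=O(\lambda^\infty)$. We may thus replace $\rho$ by $\rho_\Lambda$, also in the centering of $F_f$ and $F_g$.

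Step 4. The correlation is now $\langle e^{-itH}F_g\rho_\Lambda^{1/2},F_fe^{-itH}\rho_\Lambda^{1/2}\rangle$. All operators conserve $N$, so we may restrict to $N\le\lambda^{-7}$. By Duhamel's formula and Step 1, it suffices to show that
$$\sup_s\|Qe^{-isH_\Lambda}X\|_2=O(\lambda^\infty)\qquad\text{for }X=\rho_\Lambda^{1/2}\text{ and }X=F_g\rho_\Lambda^{1/2}.$$
By (3.2), up to an arbitrarily high power of $\lambda$, we have $X=\rho_\Lambda^{1/2}Y$ with $\|Y\|\lessapprox L^{3/2}$. Finally, $\|Qe^{-isH_\Lambda}\rho_\Lambda^{1/2}Y\|_2\le\|Q\rho_\Lambda^{1/2}\|_2\|Y\|=O(\lambda^\infty)$. ∎

The modes with $|k|>4\Lambda$ now factor out, and we discard them. We write $\Omega_\lambda=\rho_\Lambda^{1/2}\in\mathfrak F$ and $\mathbb L=[H_\Lambda,\cdot\,]$. Then $\mathbb L\Omega_\lambda=0$ and $\|\mathbb L\|\lessapprox L^3$.

### 3.3 Dressing the vacuum

**Lemma 3.4 (The Gibbs state as a vacuum).** *There are anti-self-adjoint operators $R_1,\dots,R_{30}$, each a finite sum of regular vertices of types $(p,0)$ and $(0,p)$, such that $W=\exp\big(\sum_m\lambda^mR_m\big)$ satisfies*
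$$\|W^*\Omega_\lambda-z\Omega\|\lessapprox\lambda^{12}\qquad\text{for some }|z|=1.$$
*The $R_m$ commute with $\mathcal T$, the charge and spin rotations.*

*Proof.* Take $\theta=0$ and $M=30$ in Lemma 3.2, and write $a_{k\sigma}^{(M)}=e^{-\beta\varepsilon(k)/2}Y_{k\sigma}$. Define
$$B_{k\sigma}=u(k)\,\ell(a_{k\sigma})-v(k)\,r(Y_{k\sigma}),\qquad\mathcal P=\sum_{k,\sigma}\big(B_{k\sigma}^*B_{k\sigma}+\mathcal TB_{k\sigma}^*B_{k\sigma}\mathcal T\big).$$
Then $\mathcal P\ge0$, it has the required symmetries, and (3.2) gives $\langle\Omega_\lambda,\mathcal P\Omega_\lambda\rangle\lessapprox\lambda^{62}L^6=\lambda^{50}$. At order zero, $B_k=b_k$. So $\mathcal P=\mathcal N+\sum_{m\ge1}\lambda^m\mathcal P_m$, where the sum is finite and each $\mathcal P_m$ is a constant plus regular vertices.

In the Taylor expansion of $W^*\mathcal PW$, the coefficient of $\lambda^m$ is $[\mathcal N,R_m]$ plus a self-adjoint expression that depends only on $R_1,\dots,R_{m-1}$. For $T$ of type $(p,0)$, we have $[\mathcal N,T]=pT$. We can therefore choose $R_m$ recursively so that this coefficient has no vertices of type $(p,0)$ or $(0,p)$. This choice preserves the symmetries.

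The Taylor remainder consists of iterated commutators conjugated by unitaries. By Lemma 2.2, its norm is $\lessapprox\lambda^{31}L^3=\lambda^{25}$. The mixed vertices carry a factor $\lambda$, so Lemma 2.2 bounds them by $\mathcal N/2$. If $e$ denotes the constant term, we obtain
$$W^*\mathcal PW\ge e+\tfrac12\mathcal N-\lambda^{25-o(1)},\qquad 0\le\langle\Omega,W^*\mathcal PW\Omega\rangle\le e+\lambda^{25-o(1)}.$$
Hence $\langle W^*\Omega_\lambda,\mathcal NW^*\Omega_\lambda\rangle\lessapprox\lambda^{25}$, which implies the claim. ∎

### 3.4 Conclusion

*Proof of Proposition 3.1.* Set $K=W^*\mathbb LW$ and expand it to order 30. The remainder has norm $\lessapprox\lambda^{25}$. By Lemma 3.4, $\|K\Omega\|\lessapprox L^3\lambda^{12}=\lambda^6$.

Consequently the constant term is $\lessapprox\lambda^6$, and for each $p$ the sum $T_p$ of the vertices of type $(p,0)$ satisfies $\|T_p\Omega\|\lessapprox\lambda^6$. On level $n$, the norms of $T_p$ and $T_p^*$ are at most $(n+p)^{p/2}\|T_p\Omega\|$. We put these terms in $K_3$, together with the remainder and the mixed vertices of order at least three.

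At first order, the commutator of $[H_0,\cdot\,]$ with $R_1$ contains no mixed vertex. The mixed terms at this order are therefore those of $[V_\Lambda,\cdot\,]$. They are $A$, $A^*$, $Z_0$, and a vertex of type $(1,1)$, which we include in $K_0$. By charge and spin conservation, vertices of type $(1,1)$ are diagonal in the internal indices. The remaining properties follow from the symmetries of $W$ and $\mathbb L$.

By Lemma 3.3, the correlation equals $\langle W^*\ell(F_g)\Omega_\lambda,e^{itK}W^*\ell(F_f)\Omega_\lambda\rangle+o(1)$. Expand $W^*\ell(F_f)W$ to order 30. A regular vertex of type $(p,0)$ maps $\Omega$ to a vector of norm $\lessapprox L^{3/2}$, which compensates the normalization of $F_f$. Thus $W^*\ell(F_f)\Omega_\lambda$ equals $z\psi_f$ plus a multiple of $\Omega$, up to $\lambda^{1-o(1)}$. The multiple of $\Omega$ is $o(1)$ because $F_f$ is centered. This proves (3.1). ∎

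## 4 Evolution on the kinetic time scale

Theorem 1.1 follows from Proposition 3.1 and the next statement.

**Proposition 4.1 (Kinetic limit for $K$).** *Uniformly in $0\le\tau\le\tau_0$,*
$$\langle\psi_g,e^{i\tau\lambda^{-2}K}\psi_f\rangle\to\langle g,e^{\tau(2i\xi\cdot k-\mathcal L)}f\rangle_\nu.$$

We use time steps of length $S=\lambda^{-a}$, where from now on $a>0$ is a small exponent. Exponents denoted by $C$ do not depend on $a$, so we may assume that $S^C\le\lambda^{-1/4}$. We write
$$U_0(s)=e^{isK_0},\qquad T(s)=U_0(-s)TU_0(s),\qquad\iint=\int_0^Sds\int_0^sds'.$$
The *self-energy* is the operator on level one given by
$$\Xi=\frac1S\iint A^*(s)A(s')-iK_2^{(1,1)},$$
where $K_2^{(1,1)}$ is the part of $K_2$ of type $(1,1)$. It is a Fourier multiplier supported in $|k|\le2\Lambda$, and its derivatives of any fixed order are $O(S^C)$. Moreover $\operatorname{Re}\Xi\ge0$, since $2S\operatorname{Re}\Xi=\big|\int_0^SA(s)ds\big|^2$.

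### 4.1 Dispersive estimates

For $0\le r\le2t_0$ and $0\le\theta\le\tau_0$, let $D_y^{r,\theta}$ be defined like $D_y$, with the additional multiplier $e^{irE-\theta\Xi}$. Then
$$\{D_y^{r,\theta},D_{y'}^*\}=G_{r,\theta}(y-y'),\qquad G_{r,\theta}(y)=L^{-3}\sum_k\chi(k/2\Lambda)^2e^{ik\cdot y+irE(k)-\theta\Xi(k)}.$$

**Lemma 4.2 (Dispersion).** *We have $\|G_{r,\theta}\|_2\le C\Lambda^{3/2}$ and*
$$\|G_{r,\theta}\|_\infty\le C\Lambda^C\langle r\rangle^{-3/2}(1+\theta S^C).$$

*Proof.* The first bound is Plancherel's identity. The phase $\pm E$ is a small smooth perturbation of $|k|^2-\mu$. On $\mathbb R^3$ and for $\theta=0$, stationary phase gives the bound $C\Lambda^C\langle r\rangle^{-3/2}$, with rapid decay for $|y|\ge C\Lambda\langle r\rangle$. Since $r\le CL$, only $O(\Lambda^3)$ images matter in the Poisson summation formula. Finally, the inverse Fourier transform of $e^{-\theta\Xi}-1$ has $L^1$ norm $O(\theta S^C)$, because $\operatorname{Re}\Xi\ge0$. ∎

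**Lemma 4.3 (Smoothing).** *Let $T$ be a mixed vertex with $p\ge3$, and let $\eta\ge0$. Suppose that $\phi$ has level $n$ and solves*
$$\partial_t\phi=\big(iK_0-\lambda^2d\Gamma(\Xi)-\eta\big)\phi+T\Phi(t),\qquad\phi(0)=0.$$
*Then, for $t\le t_0$,*
$$\|\phi(t)\|^2+2\eta\int_0^t\|\phi\|^2\le C(\Lambda n)^C|T|^2\int_0^t\|\Phi\|^2.\tag{4.1}$$
*The same holds with $\Xi$ replaced by $0$, and for vectors with values in an auxiliary Hilbert space.*

*Proof.* It suffices to treat an elementary vertex (2.2). Let $\mathfrak h$ be the one-excitation space. In first quantization, the vertex is $\mathfrak t\otimes1$ followed by antisymmetrization, times a factor at most $Cn^C$. Here $\mathfrak t$ maps $\mathfrak h^{\otimes p'}$ to $\mathfrak h^{\otimes p}$. We solve the equation before antisymmetrizing.

Let $\mathcal V(r)=e^{r(iE-\lambda^2\Xi)}$, which is a contraction. The operator $\mathfrak t^*\mathcal V(r)^{\otimes p}\mathfrak t$ is an integral over $y,y'$ containing $p$ factors $G_{r,\lambda^2r}(y-y')$. As $p\ge3$, Young's inequality, (2.3) and Lemma 4.2 give
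$$\|\mathfrak t^*\mathcal V(r)^{\otimes p}\mathfrak t\|\le C\Lambda^C\|G_{r,\lambda^2r}\|_\infty=:\zeta(r),\qquad\int_0^{t_0}\zeta\le C\Lambda^C(1+\lambda S^C).$$
By Duhamel's formula, the solution with source $(\mathfrak t\otimes1)\Phi$ satisfies
$$\partial_t\|\phi\|^2+2\eta\|\phi\|^2\le2\int_0^t\zeta(t-s)\|\Phi(s)\|\|\Phi(t)\|ds.$$
We integrate in $t$ and apply Young's inequality. ∎

In particular, on levels up to $3n_0$,
$$\Big\|\int_0^{S'}T(s)ds\Big\|\lessapprox|T|S^{1/2}\qquad\text{if }p\ge3,\ S'\le S.\tag{4.2}$$
We fix $C_A=|\log\lambda|^{C}$ larger than the constant in (4.1) for $T=A$ and $n\le3n_0$.

**Lemma 4.4 (New excitations move away).** *For $\psi$ of level $n$ and every $x$,*
$$\Big(\int\big\|[D_y^{r,\theta}D_{y+x}^{r,\theta},A]\psi\big\|^2dy\Big)^{1/2}\le C(\Lambda n)^C\|G_{r,\theta}\|_\infty\|\psi\|.\tag{4.3}$$
*Consequently, for $n\le3n_0$,*
$$\pi\big(U_0(r)A\psi\big)\lessapprox\langle r\rangle^{-3/2}\|\psi\|+\pi\big(U_0(r)\psi\big),\tag{4.4}$$
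*and the last term can be omitted if $n\le2$.*

*Proof.* Decompose $A$ as in (2.2). We omit the fixed spatial shifts, which play no role. The terms with one contraction have the form
$$\int G_{r,\theta}(y-y')\,D^*_{y'}D^*_{y'}D_{y'}D^{r,\theta}_{y}\psi\,dy'.$$
By (2.3), the square of their norm in $L^2(dy)$ is at most
$$C(\Lambda n)^C\int\!\!\int|G_{r,\theta}(y-y')|^2\|D_{y'}D_y^{r,\theta}\psi\|^2dy\,dy'\le C(\Lambda n)^C\|G_{r,\theta}\|_\infty^2\|\psi\|^2.$$
The terms with two contractions have the form $\int G_{r,\theta}(y-y')^2D^*_{y'}D_{y'}\psi\,dy'$. The square of their norm is at most $C(\Lambda n)^C\|G_{r,\theta}\|_\infty^2\|G_{r,\theta}\|_2^2\|\psi\|^2$. This proves (4.3).

For (4.4), use $D_yU_0(r)=U_0(r)D_y^{r,0}$ and commute the two fields through $A$. If $n\le2$, they map $\psi$ to a multiple of $\Omega$, which $A$ annihilates. ∎

### 4.2 The particle–hole pair

Let $\mathfrak P_q$ be spanned by the vectors $\sum_\sigma b^*_{k+q,\sigma}c^*_{k\sigma}\Omega$ with $|k|\le3\Lambda$. By charge, spin and momentum conservation, it is invariant under the level-preserving operators below. We identify $\mathfrak P_q$ with $\mathfrak P_0$ through this basis.

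Define an isometry $\iota:\mathfrak P_0\to\mathcal H$ as follows. It sends $L^{-3/2}\sum h(k)b^*_{k\sigma}c^*_{k\sigma}\Omega$ to $\tilde h/(uv)$, where $\tilde h$ equals $h(k)$ on the lattice cell of $k$. Then $\iota\psi_f\to f$. On $\mathfrak P_0$, set
$$\mathcal G=\frac1{2S}\Big|\int_0^SA(s)ds\Big|^2\ge0.$$

**Lemma 4.5 (Identification of the collision operator).**

1. *On $\mathfrak P_q$, we have $K_0=\lambda^2(2\xi\cdot k+o(1))$. The operator $Z_0$ and the level-preserving part of $K_2$ have norm $\lessapprox\lambda^2$ there. Moreover $S^{-1}\iint A^*(s)A(s')=\mathcal G+O(\lambda^2S^C)$.*
2. *$\|\iota\mathcal G-\mathcal L_\Lambda\iota\|\to0$.*
3. *$\operatorname{Re}\Xi\le C$.*

*Proof.* Step 1. The first claim follows from the form of $E$. Vectors of $\mathfrak P_0$ are diagonal matrices in the occupation number basis, so $\mathcal T=1$ on $\mathfrak P_0$. A level-preserving operator that anticommutes with $\mathcal T$ therefore vanishes on $\mathfrak P_0$. For the same reason, $M_r=A^*U_0(r)A$ satisfies $M_r=M_{-r}$ there. On $\mathfrak P_0$, this gives
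$$\frac1S\iint A^*(s)A(s')=\frac12\int_{-S}^S\Big(1-\frac{|r|}S\Big)M_r\,dr=\mathcal G.\tag{4.5}$$
On pairs, all these operators consist of vertices of type $(1,1)$ and $(2,2)$. These act as a smooth multiplier and as an integral operator with smooth kernel. Replacing $0$ by $q=\lambda^2\xi$ thus produces the stated errors.

Step 2. For $|r|\le S$, the kernels of $M_r$ are Riemann sums of functions whose derivatives are $O(S^C)$. Let $M_r^\infty$ be the operator on $\mathcal H$ obtained by replacing these sums by integrals and dropping $\lambda\varepsilon_1$. Then $\|\iota M_r-M_r^\infty\iota\|\le\lambda S^C$.

By Lemmas 2.2 and 4.4, $\|M_r\|\le C\Lambda^C\langle r\rangle^{-3/2}$. This estimate is uniform in the volume and also holds for $\varepsilon_1=0$, so it holds for $M_r^\infty$ for all $r$. By (4.5), it remains to show that $\frac12\int_{\mathbb R}M_r^\infty dr=\mathcal L_\Lambda$.

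Take $q=0$, and center $F_f$ in $\rho_0$, so that $\psi_f=F_f\Omega$. We have
$$[V_\Lambda,\psi_f]=[V_\Lambda,F_f]\,\Omega+F_f[V_\Lambda,\Omega].$$
The vector $[V_\Lambda,\Omega]$ has no level-two component. Indeed, such a component would be odd under $\mathcal T$ and would lie in $\mathfrak P_0$. Hence the level-four component of the left side is $A\psi_f$.

The kernel of $[V_\Lambda,\Omega]$ contains the factor $1-e^{-\beta\Theta/2}$, so the last term does not contribute on $\{\Theta=0\}$. On that set, the kernel of $A\psi_f$ is therefore the kernel of $[V_\Lambda,F_f]\Omega$. Up to a sign, its coefficient of $\frac14L^{-9/2}b_1^*b_2^*c_4^*c_3^*\Omega$ is
$$\big(\hat w(k_1-k_3)\delta_{\sigma_1\sigma_3}\delta_{\sigma_2\sigma_4}-\hat w(k_1-k_4)\delta_{\sigma_1\sigma_4}\delta_{\sigma_2\sigma_3}\big)\,u_1u_2v_3v_4\,\Delta f\,\prod_j\chi(k_j/\Lambda).$$
The square of the first factor, summed over spins, is $4\mathcal W$. On $\{\Theta=0\}$, we have $(u_1u_2v_3v_4)^2=\nu_1\nu_2(1-\nu_3)(1-\nu_4)$. Finally, $\Theta=2(k_3-k_1)\cdot(k_4-k_1)$ is a nondegenerate quadratic form in six variables. So $\frac12\int e^{ir\Theta}dr=\pi\delta(\Theta)$ against smooth compactly supported functions. We obtain (1.3) with the cutoff factors, as required.

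Step 3. By Step 2 and Lemma 2.1, $\|\mathcal G\|\le C$. The diagonal entries of $\mathcal G$ are $\operatorname{Re}\big(\Xi_+(k)+\Xi_-(-k)\big)+O(S^CL^{-3})$. Both real parts are nonnegative, so both are bounded. ∎

### 4.3 The approximate solution

Let $\mathcal D=\mathcal G$ on $\mathfrak P_q$, and $\mathcal D=d\Gamma(\Xi)$ on levels $n\ge4$. We introduce artificial damping rates $0\le\kappa_n\le\lambda^{-1/2}$, with $\kappa_n=0$ for $n\le n_0$. The others are chosen in Section 4.5.

Define $\psi(t)=\psi_2(t)+\psi_4(t)+\dots+\psi_{2n_0}(t)$ by $\psi(0)=\psi_f$ and
$$\partial_t\psi_n=\big(iK_0-\lambda^2\mathcal D-\lambda^2\kappa_n\big)\psi_n+i\lambda A\psi_{n-2},\qquad\psi_0=0.\tag{4.6}$$
This system is triangular. We have $\|\psi_2(t)\|\le C$, and Lemma 4.3 with (2.1) gives
$$\sup_{t\le t_0}\|\psi_n(t)\|\le C(1+C_A\tau_0)^{n/4}\lessapprox1.$$

**Lemma 4.6 (Encounters are rare).** *For $4\le n\le2n_0$, $t\le t_0$ and $0\le r\le S$,*
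$$\pi\big(U_0(r)\psi_n(t)\big)\lessapprox\lambda\langle r\rangle^{-1/2}.$$

*Proof.* Fix $t$, $r$ and $x$. For $s\le t$, put $\mathbf D(s)=D_y^{r',\theta}D_{y+x}^{r',\theta}$, where $r'=r+t-s$ and $\theta=\lambda^2(t-s)$. We regard $Y_n(s)=\mathbf D(s)\psi_n(s)$ as an element of $L^2(dy;\mathfrak F)$. The quantity to estimate is $\|Y_n(t)\|$.

The time dependence of $\mathbf D$ cancels its commutator with $iK_0-\lambda^2d\Gamma(\Xi)$. Therefore
$$\partial_sY_n=\big(iK_0-\lambda^2d\Gamma(\Xi)-\lambda^2\kappa_n\big)Y_n+i\lambda AY_{n-2}+i\lambda[\mathbf D(s),A]\psi_{n-2},\qquad Y_n(0)=0.$$
By (4.3) and Lemma 4.2, the time integral of the norm of the last term is
$$\lessapprox\lambda\int_0^t\langle r+s\rangle^{-3/2}(1+\lambda^2sS^C)ds\lessapprox\lambda\langle r\rangle^{-1/2}.$$
By Lemma 4.3, the source $i\lambda AY_{n-2}$ contributes at most $(C_A\tau_0)^{1/2}\sup_s\|Y_{n-2}(s)\|$. This source vanishes for $n=4$, since $Y_2$ is a multiple of $\Omega$. Induction on $n$ and (2.1) finish the proof. ∎

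### 4.4 Error estimate for one time step

Let
$$\mathcal R=1+i\lambda\int_0^SA(s)ds-\lambda^2\iint A(s)A(s')-\lambda^2S\,\mathcal D.$$
We expand (4.6) by Duhamel's formula, using $\kappa_n\le\lambda^{-1/2}$. With $\Pi$ the projection onto levels at most $2n_0$, this gives
$$\psi(t+S)=U_0(S)\Big(\Pi\mathcal R\psi(t)-\lambda^2S\sum_n\kappa_n\psi_n(t)\Big)+O(\lambda^{5/2}S^C).\tag{4.7}$$
The exact evolution has the same expansion, without the artificial damping.

**Lemma 4.7 (One time step).** *There is $\gamma\in(0,1/4)$ such that, for all $n\le2n_0$ and $t\le t_0$,*
$$\big\|e^{iSK}\psi_n(t)-U_0(S)\mathcal R\psi_n(t)\big\|\lessapprox\lambda^{2+\gamma}S.\tag{4.8}$$

*Proof.* Write $\phi=\psi_n(t)$ and $K_1=A+Z$. We use Duhamel's formula, keeping the exact unitary group on the left in the remainders. By Lemma 2.2,
$$e^{iSK}\phi=U_0(S)\Big(1+i\lambda\int_0^SK_1(s)ds-\lambda^2\iint K_1(s)K_1(s')+i\lambda^2\int_0^SK_2(s)ds\Big)\phi+O(\lambda^{3-o(1)}S^3).$$
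We treat the terms that do not appear in $\mathcal R$.

• *Terms in which $Z$ acts first.* For $0\le s\le S$,
$$\|Z(s)\phi\|\lessapprox\lambda\langle s\rangle^{-1/2}.\tag{4.9}$$
For $n\ge4$ this follows from Lemmas 2.2 and 4.6. For $n=2$ it follows from Lemma 4.5, since $A^*\phi=0$. Hence the terms with $Z(s)$ and with $K_1(s)Z(s')$ contribute $\lessapprox\lambda^2S^{1/2}+\lambda^3S^2$.

• *The term $K_2$.* Vertices with $p\ge3$ contribute $\lessapprox\lambda^2S^{1/2}$ by (4.2). For $n\ge4$, vertices with $p'\ge2$ contribute $\lessapprox\lambda^3S$ by Lemma 4.6. What remains is $i\lambda^2SK_2^{(1,1)}\phi$, which is part of $-\lambda^2S\mathcal D\phi$. For $n=2$, the vertices with $p\le2$ either annihilate $\phi$ or preserve its level. They are negligible by Lemma 4.5.

• *The term $Z(s)A(s')$.* For $n\ge4$, let $J(s,s')$ be the second quantization of the restriction of $A^*(s)A(s')$ to level one. For $n=2$, let $J(s,s')=A^*(s)A(s')$. By the definition of $\Xi$ and Lemma 4.5, the term $-\lambda^2\iint J\phi$ supplies the rest of $-\lambda^2S\mathcal D\phi$. It remains to estimate $\iint\big(Z(s)A(s')-J(s,s')\big)\phi$.

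Put $r=s-s'$ and choose $1\le S_1\le S$. By Lemma 2.2, (4.4) and Lemma 4.6, both $Z(s)A(s')\phi$ and $J(s,s')\phi$ have norm $\lessapprox\langle r\rangle^{-3/2}+\lambda$. The region $r>S_1$ thus contributes $\lessapprox SS_1^{-1/2}+\lambda S^2$.

For $r\le S_1$, write
$$Z(s)A(s')=A(s')Z(s)+U_0(-s')\,[Z(r),A]\,U_0(s').$$
The first term is controlled by (4.9). The commutator is a sum of mixed vertices $T$ with $|T|\lessapprox S_1^C$. Those with $p\ge3$ contribute $\lessapprox S_1^CS^{1/2}$, by (4.2) applied to the integral over $s'$.

If $n\ge4$, those with $p'\ge2$ contribute $\lessapprox\lambda S^C$ by Lemma 4.6, and the part of type $(1,1)$ gives exactly $J$. If $n=2$, the vertices with $p\le2$ give exactly the level-two component, which is $J\phi$.

Altogether, the error is
$$\lessapprox\lambda^2S\big(S_1^{-1/2}+S_1^CS^{-1/2}+\lambda S^C\big).$$
Taking for $S_1$ a small power of $S$ proves (4.8). ∎

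### 4.5 Number of excitations

Define $\delta_n\ge0$ by $\delta_n^2=\lambda^2\int_0^{t_0}\|\psi_n(t)\|^2dt$.

**Lemma 4.8 (Few excitations are created).** *For every $j$, we have $\delta_{n_0}\le C_jn_0^{-j}$.*

*Proof.* Let $n\le n_0$, so that $\kappa_n=0$. Put $P_n=\|\psi_n\|^2$ and $\varphi_n=2\operatorname{Re}\langle\psi_n,\mathcal D\psi_n\rangle$. By Lemma 4.5, $0\le\varphi_n\le CnP_n$.

The group $e^{iSK}$ is unitary, and different levels are orthogonal. Taking norms in (4.8) therefore gives
$$\Big\|\int_0^SA(s)\psi_n(t)\,ds\Big\|^2=S\varphi_n(t)+O(\lambda^{\gamma-o(1)}S).\tag{4.10}$$
Next we take the squared norm of the level-$n$ component of (4.7). Its cross terms involving $A$ contain $A^*(s)\psi_n(t)$. They are $\lessapprox\lambda^2S^{1/2}+\lambda^3S^2$, as in (4.9). Using (4.10), and decreasing $\gamma$ if necessary, we find
$$P_n(t+S)-P_n(t)=\lambda^2S\big(\varphi_{n-2}(t)-\varphi_n(t)+O(\lambda^\gamma)\big),\qquad\varphi_0=0.$$
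We multiply by $n^j$ and sum over $n\le n_0$. Since $\big((n+2)^j-n^j\big)\varphi_n\le C_jn^jP_n$, the moment $\mathcal M=\sum_{n\le n_0}n^jP_n$ satisfies
$$\mathcal M(t+S)\le(1+C_j\lambda^2S)\mathcal M(t)+C\lambda^{2+\gamma}Sn_0^{j+1}.$$
Hence $\mathcal M\le C_j$ at all multiples of $S$ up to $t_0$. Within a time step, $\|\psi_n\|$ varies by $\lessapprox\lambda S$. As $j$ is arbitrary, the lemma follows. ∎

This decay is far from enough to neglect level $n_0$, which would require $\delta_{n_0}$ to be a power of $\lambda$. The artificial damping closes the gap. For $n>n_0$, we choose recursively
$$\kappa_n=\min\big(\delta_{n-2}^{-1},\lambda^{-1/2}\big).$$
This is well defined because (4.6) is triangular.

**Lemma 4.9 (Truncation).** *With this choice, $\sum_n\kappa_n\delta_n\to0$. Moreover $\sup_{t\le t_0}\|\psi_n(t)\|\lessapprox\lambda^{10}$ for $n\ge2n_0-2$.*

*Proof.* Since $C_A$ is bounded by a power of $n_0$, Lemma 4.8 gives $\delta_{n_0}\le C_A^{-4}$ for small $\lambda$. Lemma 4.3 gives $\kappa_n\delta_n^2\le C_A\delta_{n-2}^2$. By induction, the sequence $\delta_n$ decreases for $n\ge n_0$, and
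$$\delta_n\le\delta_{n-2}\max\big(\delta_{n-2}^{3/8},\lambda^{1/5}\big),\qquad\kappa_n\delta_n\le(C_A\delta_{n-2})^{1/2}.$$
Hence $\sum_n\kappa_n\delta_n\le C(C_A\delta_{n_0})^{1/2}\to0$.

The first inequality also shows that $\delta_n\le\lambda^{10}$ after $O(\log|\log\lambda|)$ further levels, which is much less than $n_0$. Finally, $\sup_t\|\psi_n(t)\|\le C_A^{1/2}\delta_{n-2}$ by Lemma 4.3. ∎

### 4.6 Conclusion

*Proof of Proposition 4.1.* By Lemma 4.9, the projection $\Pi$ can be omitted in (4.7). We sum (4.8) over $n$ and decrease $\gamma$ once more to obtain
$$\|e^{iSK}\psi(t)-\psi(t+S)\|\le C\lambda^{2+\gamma}S+\lambda^2S\sum_n\kappa_n\|\psi_n(t)\|.$$
Since $e^{iSK}$ is unitary, these errors add up over the at most $\tau_0\lambda^{-2}/S$ time steps. We replace the sum over time steps by an integral. This costs $\lessapprox\lambda^{1/2}S$, because $\kappa_n\le\lambda^{-1/2}$ and $\|\psi_n\|$ varies by $\lessapprox\lambda S$ within a step. A last incomplete step costs $\lessapprox\lambda S$. By the Cauchy–Schwarz inequality and Lemma 4.9,
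$$\sup_{t\le t_0}\|e^{itK}\psi_f-\psi(t)\|\le C\lambda^\gamma+\tau_0^{1/2}\sum_n\kappa_n\delta_n+o(1)\to0.$$

The vector $\psi_g$ has level two, so only $\psi_2(t)=e^{t(iK_0-\lambda^2\mathcal G)}\psi_f$ contributes to the correlation. By Lemma 4.5 and Duhamel's formula for contraction semigroups,
$$\sup_{\tau\le\tau_0}\big\|\iota\psi_2(\tau\lambda^{-2})-e^{\tau(2i\xi\cdot k-\mathcal L_\Lambda)}f\big\|_\nu\to0.$$
The operators $\mathcal L_\Lambda$ are uniformly bounded and converge strongly to $\mathcal L$ by Lemma 2.1. A second use of Duhamel's formula replaces $\mathcal L_\Lambda$ by $\mathcal L$, uniformly in $\tau\le\tau_0$. Since $\iota$ is an isometry and $\iota\psi_g\to g$, this proves Proposition 4.1, and with it Theorem 1.1. ∎
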